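\documentclass[aps,pre,onecolumn,eqsecnum]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\dd}{\mathrm{d}}
\begin{document}

\title{Saturation and its breakdown in the Kraichnan passive scalar problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the structure functions $S_n$ of a steadily pumped scalar in the Kraichnan model for any dimensionality $d\ge2$ and any $0<\zeta_2<2$, without a small parameter. We prove that the scaling exponents $\zeta_n$ saturate at large $n$ if and only if $\zeta_2<1$. At $\zeta_2>1$ they lie between two constant multiples of $(\ln n)^{\zeta_2-1}$. At $\zeta_2=1$ they are unbounded but grow no faster than $(\ln\ln n)^3$. Thus the scaling is anomalous for all values of the parameters, while the plateau predicted by the large-$d$ instanton cannot extend to all $n$ if $\zeta_2\ge1$. We also estimate the probability of a front.
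\end{abstract}

\maketitle

\section*{Introduction}

A scalar stirred by a turbulent flow develops fronts, across which it changes by a finite amount over a very short distance $r$. If the probability of a front decreases only as a power of $r$, the exponents $\zeta_n$ of the structure functions stay bounded as $n\to\infty$. This extreme form of intermittency is called saturation.

The natural setting for the question is the Kraichnan model \cite{K68,FGV}, with a Gaussian velocity that is white in time. Its anomalous exponents were found by perturbation theory near limiting values of the parameters \cite{GK,CFKL,SS}, but these expansions do not reach large $n$. Kraichnan's closure gives $\zeta_n\propto\sqrt n$ \cite{K94}, whereas Yakhot \cite{Yak} and Chertkov \cite{Che} argued for a finite limit. The most detailed prediction is due to Balkovsky and Lebedev \cite{BL}. Their saddle-point calculation at $d\zeta_2\gg1$ gives a parabola followed by the plateau
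\begin{equation*}
\zeta_n=\frac{d\zeta_2^2}{8(2-\zeta_2)}\qquad\text{for}\quad n>\frac{d\zeta_2}{2(2-\zeta_2)} .
\end{equation*}
Simulations with nearly smooth velocities support saturation at $d=3$ \cite{CLMV}. On the other hand, Dombre solved mean-field equations numerically at $d=2$, $\zeta_2=4/3$, found $\zeta_n\propto\ln n$, and left the discrepancy open \cite{Dom}.

Rigorous work has constructed the model at zero diffusivity \cite{LJR,Hak} and has established anomalous dissipation and the second-order regularity \cite{Row,GGM,DGP}. For higher moments, Bagnara and Pappalettera found a sharp regularity threshold in the unforced problem \cite{BP}. It concerns time intervals containing the initial instant and, as they point out, gives no information on the steady state. Armstrong and Zahedi proved anomalous scaling in a different model, with a frozen velocity and a small Hurst exponent \cite{AZ}. A rigorous treatment of the exponents of the Kraichnan model is posed as a problem in \cite{Dri}.

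In this paper we decide when saturation occurs. The answer depends on whether the cloud of Lagrangian trajectories issued from one point has a sharp edge. For $\zeta_2<1$ it has, and two clouds can be kept apart at a fixed cost in probability per octave of scales. For $\zeta_2\ge1$ two clouds always overlap. The two-cloud geometry is that of Refs.~\cite{BL,Dom}. We also adapt three ideas from other problems: comparison with trajectories started on dyadic grids \cite{Davie}, steering a random walk by choosing among samples \cite{GHSS}, and contraction in a weighted discrete distance \cite{HM}.

Section~\ref{model} defines the model and expresses $S_n$ through the clouds. Section~\ref{clouds} states the properties of the clouds that we need. In Sec.~\ref{bounds} we derive bounds on $S_n$ from them. The main results are collected in Sec.~\ref{results} and discussed in the Conclusion. The longer proofs are given in the Appendixes.

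\section{Kraichnan Model}\label{model}

The scalar obeys $\partial_t\theta+v\cdot\nabla\theta-\kappa\nabla^2\theta=\phi$ in $\mathbb R^d$, $d\ge2$. We consider the steady state at vanishing diffusivity $\kappa$. With $\Delta\theta=\theta(x)-\theta(x')$ and $r=|x-x'|$, put
\begin{equation}
S_n(r)=\langle|\Delta\theta|^n\rangle,\qquad
\zeta_n=\liminf_{r\to0}\frac{\ln S_n(r)}{\ln r},\qquad
\bar\zeta_n=\limsup_{r\to0}\frac{\ln S_n(r)}{\ln r}.
\end{equation}
Our bounds hold for both exponents, so a pure power law need not be assumed.

\subsection{Formulation of the problem}

The velocity $v$ and the pumping $\phi$ are independent centered Gaussian fields, white in time, with spatial covariances $\mathcal V_{\alpha\beta}$ and $\chi$. Lengths are measured in units of the integral scale of the velocity, and
\begin{equation}
\mathcal V_{\alpha\beta}(x)=\int\frac{e^{ik\cdot x}\,\dd k}{(1+k^2)^{(d+\xi)/2}}
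\Bigl(\delta_{\alpha\beta}-\frac{k_\alpha k_\beta}{k^2}\Bigr),
\qquad \xi=2-\gamma,\quad 0<\gamma<2 .
\label{cov}
\end{equation}
Then $\zeta_2=\gamma$ \cite{K68}. The matrix $\mathcal K(x)=\mathcal V(0)-\mathcal V(x)$ is divergence free, is smooth at $x\ne0$, and satisfies
\begin{equation}
c\min(|x|,1)^\xi\le\mathcal K(x)\le C\min(|x|,1)^\xi .
\label{K}
\end{equation}
As $\epsilon\to0$, $\epsilon^{-\xi}\mathcal K(\epsilon x)$ tends to the homogeneous tensor $\mathcal K_0(x)$ used in \cite{BL}. The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $d$, $\gamma$, and any parameters shown as subscripts.

The function $\chi$ is smooth, isotropic, and rapidly decaying, with $\chi(0)>0$. At $d=2$ we also require $\int\chi\,\dd x=0$, without which the scalar variance is infinite. Integrating Kraichnan's equation $\nabla\cdot\mathcal K\nabla S_2=2\chi$ over a ball then shows that $S_2$ is bounded.

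\subsection{Lagrangian representation}

At zero diffusivity the model is defined by the following result of Le Jan and Raimond \cite{LJR}. Each realization of the velocity determines transition probabilities $P_{t_1,t_2}(x,\dd y)$. They obey the Chapman-Kolmogorov equation, are independent on disjoint time intervals, and are statistically stationary, homogeneous, and isotropic. We call \emph{particles} the trajectories drawn from these probabilities, independently once the velocity is given. After averaging over the velocity, any finite set of particles is a Feller process and a continuous martingale with covariations $\mathcal V(X_i-X_j)\,\dd t$. Two particles never coincide at $t>0$, even if they start together.

We count time backwards, write $P_t(x)=P_{0,t}(x,\cdot)$, and call this measure the cloud issued from $x$. The value $\theta(x)$ is the pumping accumulated by the cloud. For a fixed velocity, $\Delta\theta$ is therefore Gaussian with the variance
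\begin{equation}
A=\int_0^\infty[\mu_t]^2\dd t,\qquad \mu_t=P_t(x)-P_t(x'),\qquad
[\mu]^2=\iint\chi(y-y')\,\mu(\dd y)\mu(\dd y').
\end{equation}
Consequently, for $n\ge1$,
\begin{equation}
(cn)^{n/2}\langle A^{n/2}\rangle\le S_n\le(Cn)^{n/2}\langle A^{n/2}\rangle .
\label{SA}
\end{equation}

Let $\|\mu\|$ be the total variation norm. The seminorm $[\mu]$ is at most $\chi(0)^{1/2}\|\mu\|$, and $\|\mu_t\|$ does not increase with $t$. Given the velocity up to time $t$, the mean of the remaining part of $A$ is $-\frac12\iint S_2\,\dd\mu_t\dd\mu_t\le C_\chi\|\mu_t\|^2$. Write an integer power of the integral as a time-ordered integral and apply this estimate repeatedly, starting from the latest time. Together with Jensen's inequality this gives, for real $p\ge1$,
\begin{equation}
\Bigl\langle\Bigl(\int_T^\infty[\mu_t]^2\dd t\Bigr)^p\Bigr\rangle
\le(C_\chi p)^p\,\langle\|\mu_T\|^{2p}\rangle .
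\label{kac}
\end{equation}
In particular, every $S_n$ is bounded. The function $n\mapsto\zeta_n$ is thus nonnegative. It is concave by H\"older's inequality, and hence nondecreasing.

\section{Lagrangian Clouds}\label{clouds}

\subsection{Two particles}

The letter $z$ always denotes a nonnegative random variable attached to a time interval, with $\langle e^z\rangle\le2$ conditionally on everything preceding the interval. The separation $R$ of two particles satisfies, for $0<\delta\le1$,
\begin{equation}
\max_{t\le\tau}|R(t)-R(0)|\le C\bigl[(|R(0)|^\xi\tau z)^{1/2}+(\tau z)^{1/\gamma}\bigr]
\le\delta|R(0)|+C\delta^{-\xi/\gamma}(\tau z)^{1/\gamma}.
\label{pair}
\end{equation}
For positive measures put $\Gamma(\nu,\nu')=\iint|x-y|^\gamma\nu(\dd x)\nu'(\dd y)$. Then
\begin{equation}
\Gamma(\nu P_\tau,\nu'P_\tau)\le\tfrac32\Gamma(\nu,\nu')+C\tau z\,\|\nu\|\,\|\nu'\| .
\label{gam}
\end{equation}
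For $0<\tau\le1$ the clouds have densities, and for any unit vector $e$
\begin{gather}
\Prob\bigl(|e\cdot R(\tau)|\ge c\tau^{1/\gamma}\bigr)\ge\tfrac12\qquad\text{if }R(0)=0,
\label{split}\\
\bigl\langle\|P_\tau(x)-P_\tau(y)\|\bigr\rangle\le C\bigl(|x-y|^\gamma/\tau\bigr)^{1/4}.
\label{mix}
\end{gather}
These two-particle estimates are derived in Appendix~\ref{apair}.

\subsection{Spreading of a cloud}

A heuristic estimate, not used in the proofs, explains the role of $\gamma=1$. Trajectories split to a distance $\ell$ in a time $\ell^\gamma$. A trajectory that takes the outer branch at every such splitting moves away from the bulk of the cloud with the speed $\ell^{1-\gamma}$. For $\gamma<1$ small scales add almost nothing to this speed, so the cloud has an edge. For $\gamma>1$ the fastest of $N$ particles makes about $\ln N$ favorable choices in a time $t$ and reaches a distance $\rho$ with $\rho^\gamma\sim t(\ln N)^{\gamma-1}$.

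Accordingly, for $N\ge100$ we define
\begin{equation}
\sigma(N)=\begin{cases}1,&\gamma<1,\\ (\ln\ln N)^3,&\gamma=1,\\ (\ln N)^{\gamma-1},&\gamma>1.\end{cases}
\end{equation}
The next two statements hold for every $0<\delta<1/10$ and are proved in Appendix~\ref{aspread}.

\medskip\noindent\textbf{Rigid transport.} \emph{Let $N$ particles start in a set of diameter at most $\rho$, and let $t\le c_\delta\rho^\gamma/\sigma(N)$. With probability at least $1-\delta$, none of their separation vectors changes by more than $\delta\rho$ up to the time $t$.}

\medskip\noindent\textbf{Pulling.} \emph{Let $\nu_\pm$ be probability measures without atoms, carried by sets $\Omega_\pm$ whose union has diameter at most $\rho\le1$. Let $|w|\le\rho$ and $\mathrm{dist}(\Omega_++uw,\Omega_-)\ge4\delta\rho$ for $0\le u\le1$. Put $w_+=w$, $w_-=0$, and $t=c_\delta\rho^\gamma/\sigma(N)$, where $N\ge C_\delta$. With probability at least $\exp[-C_\delta\sigma(N)]$ there is a path $Z$ such that all but a fraction $1/N$ of the trajectories issued from each of $\nu_\pm$ obey}
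\begin{equation}
|X(t')-X(0)-Z(t')-(t'/t)w_\pm|<\delta\rho,\qquad 0\le t'\le t .
\label{pull}
\end{equation}
\emph{If $\gamma<1$, one may take $N=\infty$. If $w=0$, atoms are allowed.}

\subsection{Overlap of two clouds}\label{soverlap}

Let $\gamma\ge1$. Keep the fraction $1/M$ of the cloud $P_\tau(x)$ that lies farthest in a direction $e$, and normalize it. Drawing a point $y$ from this measure will be called a \emph{selected step}. Let $g(\tau,M)$ be the mean of $e\cdot(y-x)$, averaged over the velocity as well. No probability measure bounded by $MP_\tau(x)$ gives a larger mean. Put
\begin{equation}
G(M)=\tfrac12\liminf_{\tau\to0}\tau^{-1/\gamma}g(\tau,M).
\end{equation}
In Appendix~\ref{aoverlap} we show that $G$ is finite, that $G(2)>0$, and that $G(M)\to\infty$ as $M\to\infty$ if $\gamma=1$. There we also prove the following estimate for the overlap $O_t(x,y)=1-\frac12\|P_t(x)-P_t(y)\|$.

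\medskip\noindent\textbf{Overlap.} \emph{Take $M=2$ if $\gamma>1$, and any sufficiently large $M$ if $\gamma=1$. Let $N\ge C_M$ be an integer and $s=G(M)^\gamma N^{\gamma-1}$. If $t\le1$ and $|x-y|^\gamma\le st/64$, then}
\begin{equation}
\Prob\bigl(O_t(x,y)<\tfrac12M^{-N}\bigr)\le2e^{-cs},
\label{overlap}
\end{equation}
\emph{where $c$ does not depend on $M$ or $N$.}

\section{Bounds for Structure Functions}\label{bounds}

\subsection{Formation of a front}\label{front}

A \emph{dipole of size $\rho$} is a difference $\nu_+-\nu_-$ of two probability measures without atoms, carried by balls of radius $\rho/10$ whose centers are a distance $\rho$ apart. Apply the pulling statement to a dipole, with $2\rho$ in place of $\rho$, with $\delta=1/100$, and with $w$ equal to the vector from the negative center to the positive one. The trajectories obeying (\ref{pull}) stay in two balls of radius $0.12\rho$, whose centers separate to the distance $2\rho$. After normalization these trajectories form a dipole of size $2\rho$. We call this a \emph{doubling}. It has probability at least $e^{-C\sigma(N)}$ and creates an error of norm at most $4/N$. The norm of an error does not grow afterwards.

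Since $\chi''(0)<0$, we can fix $\rho_*\le1/2$ such that $\chi$ strictly decreases on $[0,3\rho_*]$. Consider a doubling that starts from a size $\rho\in[\rho_*/2,\rho_*]$. Throughout it, distances inside a ball are below $\rho/4$, and distances between points of different balls lie in $[3\rho/4,3\rho]$. Hence the normalized difference $\mu$ of the two retained clouds has
\[
[\mu]^2\ge2[\chi(\rho/4)-\chi(3\rho/4)]\ge c_\chi .
\]
Suppose that during this doubling $\|\mu_t-a\mu\|\le\epsilon_0a$ for some amplitude $a>0$. If $\epsilon_0\le1/10$ is a small enough constant depending on $\chi$, it follows that
\begin{equation}
A\ge c_\chi a^2/\sigma(N).
\label{last}
\end{equation}

Now start from $\mu_0=\delta_x-\delta_{x'}$ with $r\le\rho_*$. One pulling step with $w=0$ turns $\mu_0$ into a dipole of size $r$, again with an error of at most $4/N$. Follow it by $J=\lfloor\log_2(\rho_*/r)\rfloor+1$ doublings. Their conditional probabilities multiply, so that
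\begin{equation}
\Prob\bigl(A\ge c_\chi/\sigma(N)\bigr)\ge e^{-CJ\sigma(N)}
\qquad\text{if }N\ge\max\{C,\,4(J+1)/\epsilon_0\}.
\label{frontlow}
\end{equation}
For $\gamma<1$ the right-hand side is a fixed power of $r$.

For $\gamma\ge1$ and fixed $N$ the errors eventually exceed the dipole and might cancel it. They must therefore be removed from time to time. In Appendix~\ref{arepair} we do so once in every $n$ doublings, at the price of halving the amplitude. The result is
\begin{equation}
\bar\zeta_n\le C\sigma(n),\qquad n\ge C_\chi .
\label{zup}
\end{equation}

\subsection{Decay of the difference of two clouds}\label{decay}

Let $\gamma\ge1$ and let $n$ be large. Choose $M$ and $N$ in Sec.~\ref{soverlap} so that $M^N\le\sqrt n$ and $s\le\sqrt n$. For $\gamma>1$ the choice $N=\lfloor\log_2\sqrt n\rfloor$ gives $s\ge c(\ln n)^{\gamma-1}$. For $\gamma=1$ we let $M$ grow slowly enough with $n$, and then $s\to\infty$.

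Put $t_k=16^kr^\gamma$. We follow the clouds at the times $t_k-t_0$, as long as $t_k\le1$. At the $k$th of these times we assign to a pair of points the cost
\begin{equation}
d_k(x,y)=1+U/n\quad(x\ne y),\qquad d_k(x,x)=0,\qquad U=\beta|x-y|^\gamma/t_k ,
\end{equation}
where $\beta\le1$ is a small constant.

The next step has duration $\tau=15t_k$. Join $P_\tau(x)$ and $P_\tau(y)$ by a maximal coupling, that is, by a joint law under which the two end points coincide with probability $O=O_\tau(x,y)$. Use $|x_1-y_1|^\gamma\le2|x_1-x_2|^\gamma+2|x_2-y_1|^\gamma$ and average $x_2$ over $P_\tau(x)$. By (\ref{gam}), the mean of $|x_1-y_1|^\gamma$ under the coupling is at most $3|x-y|^\gamma+Ct_k(z_1+z_2)$. For small $\beta$, the mean $W$ of $d_{k+1}$ under the coupling therefore obeys
\begin{equation}
W\le1-O+\frac{U/2+z/2}{n}.
\end{equation}

Let $U_0=\beta s/8\le n$. If $U\ge U_0$, we drop $O$ and obtain
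\[
\langle W^n\rangle\le2\Bigl(1+\frac{U}{2n}\Bigr)^n\le2e^{-U_0/4}\Bigl(1+\frac Un\Bigr)^n .
\]
If $U<U_0$, the estimate (\ref{overlap}) applies and gives $\langle e^{-2nO}\rangle\le2e^{-cs}+e^{-\sqrt n}$. In this case $e^{U/2}\le(1+U/n)^n$, so the Cauchy-Schwarz inequality yields
\[
\langle W^n\rangle\le e^{U/2}\langle e^{z}\rangle^{1/2}\langle e^{-2nO}\rangle^{1/2}
\le Ce^{-cs}\Bigl(1+\frac Un\Bigr)^n .
\]
Coinciding points stay together. Thus, for all $x$ and $y$,
\begin{equation}
\langle W^n\rangle\le Ce^{-cs}\,d_k(x,y)^n .
\label{contr}
\end{equation}

Composing these couplings gives a coupling of the clouds issued from $x$ and $x'$. Let $W_k$ be its mean cost at the $k$th time. Then $W_{k+1}$ is the integral of $W$ against a measure determined by the earlier velocity. Minkowski's inequality and (\ref{contr}) give $\langle W_{k+1}^n\rangle\le Ce^{-cs}\langle W_k^n\rangle$. Moreover, $W_0^n\le e$ and $\|\mu_{t_k-t_0}\|\le2W_k$. For large $s$ the factor $C$ can be absorbed in the exponential. Since $\|\mu_t\|$ does not increase, we conclude that
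\begin{equation}
\langle\|\mu_t\|^n\rangle^{2/n}\le C\,(r^\gamma/t)^{cs/n},\qquad 0<t\le1 .
\end{equation}
The exponent $cs/n$ is below $1/2$, so the right-hand side is integrable over $0<t<1$. The times $t>1$ are covered by (\ref{kac}). Hence $\langle A^{n/2}\rangle^{2/n}\le C_\chi n\,r^{\gamma cs/n}$, and (\ref{SA}) gives
\begin{equation}
S_n(r)\le(C_\chi n)^n\,r^{cs},\qquad r\le1,\quad n\ge C .
\label{Sup}
\end{equation}

\subsection{Results for structure functions}\label{results}

We now collect the conclusions. They hold for every $d\ge2$.

For $0<\gamma<1$, Eqs.~(\ref{SA}) and (\ref{frontlow}) give a finite $\zeta_*$, depending only on $d$ and $\gamma$, such that
\begin{equation}
S_n(r)\ge(c_\chi n)^{n/2}\,r^{\zeta_*}\qquad\text{for all }n\ge1,\ r\le\rho_* .
\label{R1}
\end{equation}
Therefore $\bar\zeta_n\le\zeta_*$ for all $n$, and the exponents saturate:
\begin{equation}
\gamma\le\lim_{n\to\infty}\zeta_n\le\zeta_*<\infty .
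\label{R2}
\end{equation}

For $1<\gamma<2$, Eqs.~(\ref{zup}) and (\ref{Sup}) give, for all large $n$,
\begin{equation}
c\,(\ln n)^{\gamma-1}\le\zeta_n\le\bar\zeta_n\le C\,(\ln n)^{\gamma-1}.
\label{R3}
\end{equation}

For $\gamma=1$ the same equations give
\begin{equation}
\lim_{n\to\infty}\zeta_n=\infty,\qquad \bar\zeta_n\le C(\ln\ln n)^3\quad\text{for all large }n .
\label{R4}
\end{equation}

Finally, fix $\vartheta>0$ and consider the probability of a front, $\mathcal P(r)=\Prob(|\Delta\theta|>\vartheta)$. For $\gamma<1$, Eq.~(\ref{frontlow}) gives $\mathcal P\ge c_{\chi,\vartheta}\,r^{\zeta_*}$. For $\gamma\ge1$, Eq.~(\ref{Sup}) shows that $\mathcal P$ decreases faster than any power of $r$. For $\gamma>1$ and sufficiently small $r$ we have the two-sided estimate
\begin{equation}
c\,\ln\frac1r\Bigl(\ln\ln\frac1r\Bigr)^{\gamma-1}\le-\ln\mathcal P(r)
\le C\,\ln\frac1r\Bigl(\ln\ln\frac1r\Bigr)^{\gamma-1}.
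\label{R5}
\end{equation}
The left inequality is $\mathcal P\le S_n/\vartheta^n$ with $n=[\ln(1/r)]^{1/2}$ in (\ref{Sup}). The right one is (\ref{frontlow}) with the smallest allowed $N$. Indeed, on that event the Gaussian pumping produces $|\Delta\theta|>\vartheta$ with probability at least $\exp[-C_{\chi,\vartheta}\,\sigma(N)]$.

\section*{Conclusion}

The exponents of the Kraichnan model saturate exactly when $\zeta_2<1$, that is, when the spatial H\"older exponent $\xi/2$ of the velocity exceeds $1/2$. This range contains the value $\zeta_2=2/3$, which corresponds to Richardson's law. In all cases $\bar\zeta_n<n\zeta_2/2$ at large $n$, so the scaling is anomalous for every $d\ge2$ and every roughness.

For $\zeta_2<1$ the bound (\ref{R1}) has the form predicted by Balkovsky and Lebedev \cite{BL}, including the Gaussian factor $n^{n/2}$, and it does not require large $d$. For $\zeta_2\ge1$ their plateau cannot continue to all orders at any finite $d$. Our constants depend on $d$, so their formula may still hold as $d\to\infty$ with $n/d$ fixed. If it does, the limits of large $d$ and large $n$ do not commute. At the parameters studied by Dombre \cite{Dom} the exponents are indeed unbounded, but they grow as $(\ln n)^{1/3}$ and not as $\ln n$. Such slow growth would be hard to distinguish from a plateau in a simulation.

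We have not computed the limit in (\ref{R2}), the best constants in (\ref{R3}), or the exact growth rate at $\gamma=1$. Nor have we proved that $\zeta_n=\bar\zeta_n$. The proofs use the independence of the velocity at different times and do not cover flows with memory.

\appendix

\section{Single Pair of Particles}\label{apair}

Let $a_*=\max_{t\le\tau}|R(t)-R(0)|$. Until $|R-R(0)|$ reaches $a$, the quadratic variation of each component of $R$ is at most $C\tau(|R(0)|+a)^\xi$, by (\ref{K}). The exponential martingale inequality gives
\[
\Prob(a_*\ge a)\le2d\exp\Bigl[-\frac{ca^2}{\tau(|R(0)|+a)^\xi}\Bigr].
\]
The fraction increases with $a$. Hence $z=ca_*^2/[\tau(|R(0)|+a_*)^\xi]$ has $\langle e^z\rangle\le2$ for small $c$. Solving for $a_*$ gives the first inequality in (\ref{pair}), and Young's inequality gives the second. For small $\delta$ it follows that $|R(\tau)|^\gamma\le\frac32|R(0)|^\gamma+C\tau z$. Averaging over the two particles at a fixed velocity yields (\ref{gam}), since Jensen's inequality preserves $\langle e^z\rangle\le2$.

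The generator $\mathcal M=\nabla\cdot\mathcal K\nabla$ of $R$ is self-adjoint. As in \cite{Hak,Row}, we estimate its kernel by a weighted functional inequality. The Caffarelli-Kohn-Nirenberg inequality \cite{CKN} states that $\|f\|_{2d/(d-\gamma)}^2\le C\int|x|^\xi|\nabla f|^2$. Combine it, by a partition of unity, with the ordinary Sobolev inequality away from the origin. This gives
\[
\|f\|_{2d/(d-\gamma)}^2\le C\int(\nabla f\cdot\mathcal K\nabla f+f^2).
\]
Such an inequality implies that the kernel of $e^{\tau\mathcal M}$ is at most $C\tau^{-d/\gamma}$ for $\tau\le1$ \cite[Sec.~2.4]{Davies}. By the Feller property this holds for every starting point, including $R(0)=0$. By (\ref{pair}), a separation started at zero lies in a ball of radius $C\tau^{1/\gamma}$ with probability at least $3/4$. A thin slab in this ball has probability below $1/4$, which proves (\ref{split}).

Let $\psi$ be a radial mollifier of small width, and put $F=e^{\tau\mathcal M}(\psi*\psi)$. Then $\langle\|\psi*P_\tau(x)\|_2^2\rangle=F(0)\le C\tau^{-d/\gamma}$ uniformly in the width, so the clouds have densities. Factor $\mathcal Me^{\tau\mathcal M}$ as $e^{\tau\mathcal M/3}(\mathcal Me^{\tau\mathcal M/3})e^{\tau\mathcal M/3}$. The kernel bound and the spectral theorem give $|\mathcal MF|\le C\tau^{-1-d/\gamma}$. Since $F$ is radial, integration over a ball of radius $r\le1$ yields $r^\xi|F'(r)|\le Cr\tau^{-1-d/\gamma}$. Therefore, with $\mu=P_\tau(x)-P_\tau(y)$ and $u=|x-y|^\gamma/\tau\le1$,
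\[
\langle\|\psi*\mu\|_2^2\rangle=2[F(0)-F(|x-y|)]\le Cu\,\tau^{-d/\gamma}.
\]
Take a ball of radius $\Lambda\tau^{1/\gamma}$ around an extra particle issued from $x$. Use the Cauchy-Schwarz inequality inside the ball and (\ref{pair}) outside it. Removing the mollifier, we get $\langle\|\mu\|\rangle\le C\Lambda^{d/2}u^{1/2}+Ce^{-c\Lambda^\gamma}$. The choice $\Lambda^\gamma=C\ln(2/u)$ proves (\ref{mix}).

\section{Many Particles}\label{aspread}

\subsection{Comparison of scales}

We first prove rigid transport. Only the scale-invariant estimate (\ref{pair}) is used, so we set $\rho=1$. Call one of the particles $X_0$, and fix a small $h>0$.

At level $k=0,1,\dots$ divide $[0,t]$ into $2^k$ intervals of length $\tau_k=2^{-k}t$. At the start of each interval release auxiliary particles, called markers, from all sites of a cubic lattice centered at the current position of $X_0$. The spacing is $2h_k/\sqrt d$, so every point is within $h_k$ of a site. The numbers $h_k\le h$ and $\delta_k\le1$ are chosen below.

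Let $X$ be one of the $N$ particles. Let $Y_{k,j}$ be the marker released nearest to it in the $j$th interval of level $k$. Denote by $e_{k,j}$ the maximum of $|X-Y_{k,j}|$ over that interval, and put $E_k=\sum_je_{k,j}$.

Write $\eta(z)=C\delta_k^{-\xi/\gamma}(\tau_kz)^{1/\gamma}$. On the first half of the interval, apply (\ref{pair}) to the markers $Y_{k,j}$ and $Y_{k+1,2j}$. This gives
\[
|X-Y_{k,j}|\le y:=e_{k+1,2j}+(1+\delta_k)(h_k+h_{k+1})+\eta(z_{k,2j}).
\]
On the second half, the markers $Y_{k,j}$ and $Y_{k+1,2j+1}$ give
\[
|X-Y_{k,j}|\le e_{k+1,2j+1}+(1+\delta_k)(y+h_{k+1})+\eta(z_{k,2j+1}).
\]
Summing over $j$, we obtain
\begin{equation}
E_k\le(1+\delta_k)E_{k+1}+C2^k(h_k+h_{k+1})
+C\delta_k^{-\xi/\gamma}\tau_k^{1/\gamma}\sum_{i<2^{k+1}}z_{k,i}^{1/\gamma}.
\label{rec}
\end{equation}
The variables $z_{k,i}$ belong to pairs of markers, so they can be bounded independently of $N$.

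Below we show that, if $t\le c_h/\sigma(N)$, then with probability at least $1-2h$ all $N$ particles have $E_0\le Ch$. This suffices. The number of level-zero markers within distance $2$ of $X_0$ is at most $(C/h_0)^d$, and with our choices it is at most $C_h\sigma(N)^C$. By (\ref{pair}) and a union bound, with probability at least $1-h$ they all keep their separations from $X_0$ to within $h$, provided $c_h$ is small. All separations of the particles then change by at most $Ch$, and we take $h=c\delta$.

\subsection{The case $\gamma<1$}

Take $h_k=h4^{-k}$ and a constant $\delta_k=\delta_0$ with $2(1+\delta_0)<\min(4,2^{1/\gamma})$. For each $X$, take the maxima defining $e_{k,j}$ only up to the first time when $|X-X_0|=3$. The inequality (\ref{rec}) remains true, and only markers released within distance $4$ of $X_0$ enter it.

At level $k$ there are at most $2^{k+1}(C4^k/h)^{2d}$ relevant pairs of markers. By a union bound, with probability at least $1-h$ all of them have $z\le C_h(k+1)$, for every $k$. Iteration of (\ref{rec}) then produces convergent series:
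\[
E_0\le(1+\delta_0)^mE_m+Ch+C_ht^{1/\gamma}\qquad\text{for every }m .
\]
The marker $Y_{m,j}$ is chosen at its release, so (\ref{pair}) also applies to the pair $X$, $Y_{m,j}$. There are $N2^m$ such pairs. By the Borel-Cantelli lemma they all have $z\le2m$ once $m$ is large. Then
\[
E_m\le C2^m\bigl[h_m+(m\tau_m)^{1/\gamma}\bigr],
\]
and $(1+\delta_0)^mE_m\to0$. Thus $E_0\le Ch$ for $t\le c_h$, whatever the value of $N$. Together with the bound on the level-zero markers, this also shows that the distance $3$ is never reached.

\subsection{The case $\gamma\ge1$}

We stop at the level $m$ defined by $2^{m-1}<\ln N\le2^m$. Put $\delta_k=(m+1-k)^{-2}$ if $\gamma>1$ and $\delta_k=(m+1)^{-1}$ if $\gamma=1$. Take $h_k=h\delta_k2^{-k}$. Note that $\sum_{k\le m}\delta_k\le2$ and $z^{1/\gamma}\le1+z$.

At level $m$, the variables $z_j$ of the successive pairs $X$, $Y_{m,j}$ satisfy $\langle\exp\sum_jz_j\rangle\le2^{2^m}$. Their sum exceeds $2^{m+1}+\ln(1/h)$ with probability at most $h/N$. With probability at least $1-h$, therefore, all the particles have
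\begin{equation}
E_m\le2h+C_ht^{1/\gamma}2^{m(1-1/\gamma)} .
\label{base}
\end{equation}

For $k\le m$, describe a sequence of level-$k$ markers, one in each interval, by a code $q=(q_j)$ with $q_j\in\mathbb Z^d$. Here $q_j$ is the lattice offset of the $j$th marker, at its release, from the site nearest to the preceding marker. For $j=0$ it is the offset from $X_0$. Put $I(q)=(d+1)\sum_j\ln(1+|q_j|)$, so that $\sum_qe^{-I(q)}\le C^{2^k}$.

Fix codes $q$ and $q'$ of levels $k$ and $k+1$. They select each pair of markers using only the past, and hence $\langle\exp\sum_iz_{k,i}\rangle\le2^{2^{k+1}}$. A union bound with the weights $e^{-I(q)-I(q')}$ shows that, with probability at least $1-h$,
\begin{equation}
\sum_iz_{k,i}\le C_h2^k+I(q)+I(q')\qquad\text{for all }k<m\text{ and all }q,q' .
\label{codes}
\end{equation}

The markers that follow $X$ have $|q_j|\le C(1+e_{k,j-1}/h_k)$, where $e_{k,-1}=1$. Let $E=\max_{k\le m}E_k$, which is finite. By the concavity of the logarithm, their code satisfies $I(q)\le C_h2^k\ln[(2+E)/\delta_k]$. Substituting (\ref{base}) and (\ref{codes}) into (\ref{rec}), we get
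\[
E\le Ch+C_ht^{1/\gamma}B\ln(2+E),\qquad
B=\sum_{k\le m}2^{k(1-1/\gamma)}\delta_k^{-\xi/\gamma}\ln\frac2{\delta_k}.
\]
We have $B\le C2^{m(1-1/\gamma)}$ for $\gamma>1$ and $B\le Cm^2\ln m$ for $\gamma=1$. In both cases $B^\gamma\le C\sigma(N)$. For $t\le c_h/\sigma(N)$ it follows that $E\le Ch+h\ln(2+E)$, whence $E\le Ch$. This completes the proof of rigid transport.

\subsection{Pulling two clouds apart}

Let $Z$ be the displacement of a leader particle started at a point of $\Omega_-$. Draw $N'=\lceil N^2\rceil$ particles from each of $\nu_\pm$, and count the leader in the negative group. Let $T$ be the first time at which (\ref{pull}) fails for one of them. We claim that
\begin{equation}
\Prob(T>t)\ge p:=\exp[-C_\delta\sigma(N)] .
\label{pT}
\end{equation}
For $w=0$ this follows at once from rigid transport, since $\sigma(2N'+1)\le C\sigma(N)$.

For $w\ne0$ the particles are distinct, so their covariance matrix $\hat{\mathcal V}=(\mathcal V(X_i-X_j))$ is positive definite. Let $b$ be the drift vector that equals $w/t$ for the positive particles and zero for the others. Before $T$ the two groups are at least $2\delta\rho$ apart and lie within $4\rho$ of the leader. At each such time choose a cutoff $\psi$, smooth on the scale $\delta\rho$, that equals $1$ near the positive group and $0$ near the negative group and vanishes beyond $5\rho$ from the leader. With $x$ measured from the leader, the field
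\[
u_\alpha=\frac{\partial_\beta[\psi\,(w_\alpha x_\beta-w_\beta x_\alpha)]}{(d-1)\,t}
\]
is divergence free and takes the values $b$ at the particles. The Cauchy-Schwarz inequality in Fourier space, with the weight in (\ref{cov}), gives
\[
b\cdot\hat{\mathcal V}^{-1}b\le C\int|\hat u(k)|^2(1+k^2)^{(d+\xi)/2}\dd k
\le C_\delta\,\rho^{2-\xi}/t^2 .
\]
By Girsanov's theorem, adding the drift $b$ up to the time $\min(T,t)$ changes the measure by a density $L$ with $\langle L^2\rangle\le\exp(C_\delta\rho^\gamma/t)$.

Under the new measure each group, after subtraction of its common drift, solves the original martingale problem up to $T$. That problem has a unique solution, since the coefficients are smooth and nondegenerate for distinct points and collisions do not occur \cite{SV}. Thus rigid transport, with $\delta/4$ in place of $\delta$, applies to each group. The separation of one positive particle from the leader, less the drift, is a martingale with quadratic variation at most $C\rho^\xi t\ll\delta^2\rho^2$. Hence $T>t$ has probability at least $1/2$ under the new measure. The Cauchy-Schwarz inequality gives $\Prob(T>t)\ge1/(4\langle L^2\rangle)$, which is (\ref{pT}).

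Given the velocity and the leader, let $f_\pm$ be the fractions of the trajectories from $\nu_\pm$ that obey (\ref{pull}). Then (\ref{pT}) reads $\langle(f_+f_-)^{N'}\rangle\ge p$. With probability at least $p/2$ we therefore have
\[
f_\pm\ge(p/2)^{1/N'}\ge1-1/N .
\]
For $\gamma<1$ neither $t$ nor $p$ depends on $N$. Letting $N\to\infty$ gives $\Prob(f_+=f_-=1)\ge p$.

\section{Selected Trajectories}\label{aoverlap}

\subsection{Gain from selection}

Take two particles issued from one point and keep the one that is farther along $e$. For a given velocity its law is at most $2P_\tau$. Its mean displacement along $e$ is $\frac12\langle|e\cdot R(\tau)|\rangle$. By (\ref{split}), $G(2)>0$.

Let $\Delta_1$ be the difference between a selected step and an ordinary step from the same point, drawn independently given the velocity. Its law is at most $M$ times the law of $R(\tau)$ with $R(0)=0$. Since $\gamma\ge1$, Eq.~(\ref{pair}) gives
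\begin{equation}
\bigl\langle\exp(c|\Delta_1|/\tau^{1/\gamma})\bigr\rangle\le CM .
\label{D1}
\end{equation}
In particular, $G(M)$ is finite.

Now let $\gamma=1$, and fix $M$ and $0<\delta<1/2$. Move a point freely for a time $\delta t$, and then by $J$ selected steps in the direction $e$, each of duration $\tau=(1-\delta)t/J$. For a given velocity the law of the end point is at most $M^JP_t$. Its mean displacement along $e$ is $Jg(\tau,M)$.

Let $D$ be the separation of two such points, issued together and independent given the velocity. By homogeneity their mean steps are equal, so $D$ is a Markov chain and a martingale. Its step is that of an ordinary pair plus two terms obeying (\ref{D1}). When $|D|$ is of order $t$, the ordinary step has size $(t\tau)^{1/2}$, while the two extra terms have size $C_M\tau$. Let $t\to0$ and $J\to\infty$. The steps of $D/t$ then have covariance $(\tau/t)[2\mathcal K_0(D/t)+o(1)]$ and fourth moments $O(\tau^2/t^2)$, locally uniformly away from the origin.

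By the diffusion approximation theorem \cite[Sec.~11.2]{SV}, a martingale chain with these properties converges to the diffusion with generator $\nabla\cdot\mathcal K_0\nabla$, as long as the latter stays away from the origin. This diffusion never reaches the origin, because its modulus is proportional to a squared Bessel process of dimension $2d$. The laws of $D(\delta t)/t$ are tight and have bounded densities, by Appendix~\ref{apair}. The same argument applies to an ordinary pair, which has the same law at the time $\delta t$. Thus $D(t)/t$ and $R(t)/t$ have the same limit laws.

By (\ref{split}), it follows that $\langle|e\cdot D(t)|\rangle\ge4c_*t$ for all small $t$ and large $J$, with $c_*>0$ independent of $M$ and $\delta$. Keeping the farther of the two points gives $g(t,2M^J)\ge Jg(\tau,M)+2c_*t$. For a fixed large $J$ this means that
\[
G(2M^J)\ge(1-\delta)G(M)+c_* .
\]
Choose $\delta$ so that $\delta G(M)\le c_*/2$. Then $G$ has increased by at least $c_*/2$. Since $M$ was arbitrary and $G$ is nondecreasing, $G(M)\to\infty$.

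\subsection{Merging of two trajectories}

We prove (\ref{overlap}). Measure time in units of $\tau=t/N$ and length in units of $\tau^{1/\gamma}$. For large $N$ a selected step gains at least $G=G(M)$ on average. Put
\[
R_*=GN,\qquad \lambda=c_1GR_*^{-\xi},
\]
where $c_1$ is a small constant. Then $\lambda R_*=c_1s$. As $N\to\infty$ at fixed $M$, both $\lambda$ and $\lambda R_*^{\xi/2}$ tend to zero. The hypothesis implies $|x-y|\le R_*/8$.

We move two points $X$ and $Y$ from $x$ and $y$, and write $D=X-Y$. The rule depends on a distance $b$, which is fixed below independently of $N$.
\begin{itemize}
\item If $|D|>b$, then $Y$ makes an ordinary step and $X$ makes a selected step in the direction $-D/|D|$.
\item If $0<|D|\le b$, the next $m$ time units are spent on a maximal coupling. By (\ref{mix}) we can choose $m=m(b)$ so that the points merge with probability at least $1/2$.
\item Once merged, the points move together by ordinary steps.
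\end{itemize}
Let $T$ be the first decision time at which $|D|>R_*$ or the elapsed time is at least $N/2$. After $T$ only ordinary steps are used. For $N\ge2m$ we have $T\le N$.

For a given velocity, the final law of $Y$ is $P_t(y)$, and that of $X$ is at most $M^NP_t(x)$. Therefore
\begin{equation}
\Prob(\text{merging}\mid v)\le M^NO_t(x,y).
\label{merge}
\end{equation}

Put $\Phi=e^{\lambda|D|}$ before merging and $\Phi=0$ afterwards. We show that $\Phi e^{\lambda Gj/2}$, taken at the decision times $j\le T$, is a supermartingale.

Let $b<|D|\le R_*$. The increment of $D$ is $\Delta=\Delta_0+\Delta_1$. Here $\Delta_0$ is the increment of an ordinary pair, with $|\Delta_0|\le C|D|^{\xi/2}(1+z)$, and $\Delta_1$ obeys (\ref{D1}). From $|D+\Delta|\le|D|+(2D\cdot\Delta+|\Delta|^2)/(2|D|)$ we get
\[
\langle|D+\Delta|-|D|\rangle\le-G+C|D|^{\xi-1}+C_M/|D|\le-\tfrac34G .
\]
The last inequality holds for large $b$. If $\gamma>1$, this is because $\xi<1$. If $\gamma=1$, it requires $G\ge8C$, which is the reason for taking $M$ large.

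For large $N$ we also have $\langle|\Delta|^2e^{\lambda|\Delta|}\rangle\le CR_*^\xi$, with $C$ independent of $M$. Using $e^u\le1+u+u^2e^{|u|}$, we see that the step multiplies the mean of $\Phi$ by at most
\[
1-\tfrac34\lambda G+Cc_1\lambda G\le e^{-\lambda G/2},
\]
provided $c_1$ is small.

Let $0<|D|\le b$. Compare each end point of the maximal coupling with an extra ordinary particle. By (\ref{pair}), the new $|D|$ has an exponential moment bounded independently of $N$. The new mean of $\Phi$ is therefore at most $\frac12+O(\lambda)$. For large $N$ this is below $e^{-\lambda Gm/2}\Phi$. The supermartingale property is proved.

If the points have not merged by the time $T$, then $\Phi e^{\lambda GT/2}\ge e^{\lambda R_*/4}$. The initial value is at most $e^{\lambda R_*/8}$. Thus merging fails with probability at most $e^{-c_1s/8}$. Markov's inequality and (\ref{merge}) now give (\ref{overlap}).

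\section{Restoring the Dipole}\label{arepair}

Here $\gamma\ge1$, and we prove (\ref{zup}). Let $\mu$ be a signed measure of zero total mass and without atoms. We say that it is in the state $(\rho,a,\epsilon,B)$ if, for some dipole $\nu_+-\nu_-$ of size $\rho$,
\[
\|\mu-a(\nu_+-\nu_-)\|\le\epsilon a,\qquad \Gamma(|\mu|,|\mu|)\le Ba^2\rho^\gamma .
\]
We always have $\epsilon\le\epsilon_0\le1/10$, so $\|\mu\|\le3a$.

\subsection{Effect of a doubling}

A doubling takes $(\rho,a,\epsilon)$ to $(2\rho,a,\epsilon+4/N)$. To control $B$, use $|\mu P_t|\le|\mu|P_t$ and (\ref{gam}). Discard the event $z>C\sigma(N)$, with $C$ so large that at least half of the probability of the doubling remains. Since $t\sigma(N)\le C\rho^\gamma$ and $2^\gamma\ge2$, the new value of $B$ is at most $\frac34B+C$. Repeated doublings therefore bring $B$ below a constant $B_0$ that does not depend on $N$.

\subsection{Removal of the error}

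We show that the state $(\rho,a,\epsilon_0,B_0)$ passes, with probability at least $p_1>0$, to a state $(\Lambda\rho,a',\epsilon_0/2,B_1)$ with $a'\ge a/2$. The constants $\Lambda$, $B_1$, and $p_1$ depend only on $d$, $\gamma$, and $\epsilon_0$, and we assume $\Lambda\rho\le1$. Let $\eta$ be a small multiple of $\epsilon_0$.

First we cut the measure in two. The positive ball carries a $|\mu|$-mass of at least $0.9a$. By the bound on $\Gamma$, the $|\mu|$-mass outside a concentric ball of radius $\Lambda_0\rho$ is at most $\eta a$, for a suitable $\Lambda_0\ge2$. Divide the gap between the two balls of the dipole into $\lceil3/\eta\rceil$ equal parallel slabs. One of them has $|\mu|$-mass at most $\eta a$. Removing it from the large ball leaves two sets $\Omega_\pm$, with
\[
a':=\mu(\Omega_+)\in[0.9a,1.1a],\qquad |\mu(\Omega_-)+a'|\le2\eta a .
\]

Next we slide the two parts along the slab. Apply the pulling statement on the scale $\Lambda\rho\ge2\Lambda_0\rho$ to the normalized restrictions of $|\mu|$ to $\Omega_\pm$. Take $w$ parallel to the slab with $|w|=\Lambda\rho$. Choose $\delta$ so that $4\delta\Lambda\rho$ is below the width of the slab, and take a fixed $N\ge\max(C_\delta,1/\eta)$. With probability bounded below, $\mu$ becomes $m_++m_-$ plus an error of norm $O(\eta a)$. The signed measures $m_\pm$ have total masses $\pm a'+O(\eta a)$. They are carried by balls of radius $2\Lambda_0\rho$, whose centers $y_\pm$ are a distance $\Lambda\rho$ apart.

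Finally we let each part mix for a time $\tau=(\Lambda_1\rho)^\gamma$. By (\ref{mix}),
\[
\bigl\langle\|m_\pm P_\tau-m_\pm(\mathbb R^d)P_\tau(y_\pm)\|\bigr\rangle\le Ca(\Lambda_0/\Lambda_1)^{\gamma/4}.
\]
Choose $\Lambda_1$ so that both norms are at most $\eta a$ with probability at least $3/4$. Then choose $\Lambda\gg\Lambda_1$. Let $Z$ be the displacement of an extra particle issued from $y_-$. By (\ref{pair}) and Markov's inequality, with probability at least $3/4$ each cloud $P_\tau(y_\pm)$ has all but a mass $\eta$ within $\Lambda\rho/10$ of $y_\pm+Z$.

On the intersection of these events, the evolved measure is $a'$ times a dipole of size $\Lambda\rho$, with an error $O(\eta a)\le\epsilon_0a'/2$. The bound with $B_1$ follows from (\ref{gam}) after discarding sufficiently large values of $z$.

\subsection{Iteration}

Fix a large integer $n$. A cycle consists of one removal of the error followed by $n$ doublings with $N=8n/\epsilon_0$. The doublings add $\epsilon_0/2$ to the relative error and bring $B$ from $B_1$ below $B_0$, so the cycle can be repeated. In the first cycle the removal is replaced by a pulling step with $w=0$ and fixed $N$. This step takes $\delta_x-\delta_{x'}$ to a state $(r,1,\epsilon_0/2,B_1)$, after enlarging $B_1$ and decreasing $p_1$ if necessary.

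Each cycle has conditional probability at least $p_1e^{-Cn\sigma(n)}$ and reduces the amplitude by at most a factor of $2$. Start from $r_J=\rho_*2^{1-nJ}\Lambda^{1-J}$ and perform $J$ cycles. The last doubling begins at the size $\rho_*$, so (\ref{last}) and (\ref{SA}) give
\[
S_n(r_J)\ge c_{\chi,n}\bigl[2^{-n}p_1e^{-Cn\sigma(n)}\bigr]^J\ge c_{\chi,n}\,r_J^{\,C\sigma(n)}
\]
for $n\ge C_\chi$.

For an arbitrary small $r$, take the largest $r_J\le r$. A vector of length $r_J$ is a sum of two vectors of length $r$, so $S_n(r_J)\le2^nS_n(r)$. Since $r/r_J\le2^n\Lambda$, Eq.~(\ref{zup}) follows for integer $n$. For noninteger $n$ the same argument applies with $\lceil n\rceil$ doublings in each cycle.

\begin{thebibliography}{99}
\bibitem{K68} R. H. Kraichnan, Phys. Fluids \textbf{11}, 945 (1968).
\bibitem{FGV} G. Falkovich, K. Gawedzki, and M. Vergassola, Rev. Mod. Phys. \textbf{73}, 913 (2001).
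\bibitem{GK} K. Gawedzki and A. Kupiainen, Phys. Rev. Lett. \textbf{75}, 3834 (1995).
\bibitem{CFKL} M. Chertkov, G. Falkovich, I. Kolokolov, and V. Lebedev, Phys. Rev. E \textbf{52}, 4924 (1995).
\bibitem{SS} B. Shraiman and E. Siggia, C. R. Acad. Sci., Ser. II \textbf{321}, 279 (1995).
\bibitem{K94} R. H. Kraichnan, Phys. Rev. Lett. \textbf{72}, 1016 (1994).
\bibitem{Yak} V. Yakhot, Phys. Rev. E \textbf{55}, 329 (1997).
\bibitem{Che} M. Chertkov, Phys. Rev. E \textbf{55}, 2722 (1997).
\bibitem{BL} E. Balkovsky and V. Lebedev, Phys. Rev. E \textbf{58}, 5776 (1998); arXiv:chao-dyn/9803018.
\bibitem{CLMV} A. Celani, A. Lanotte, A. Mazzino, and M. Vergassola, Phys. Rev. Lett. \textbf{84}, 2385 (2000); Phys. Fluids \textbf{13}, 1768 (2001).
\bibitem{Dom} T. Dombre, \emph{Bose-like condensation of Lagrangian particles and higher-order statistics in passive scalar turbulent advection}, arXiv:1008.3971.
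\bibitem{LJR} Y. Le Jan and O. Raimond, Ann. Probab. \textbf{30}, 826 (2002); \textbf{32}, 1247 (2004).
\bibitem{Hak} V. Hakulinen, Commun. Math. Phys. \textbf{235}, 1 (2003).
\bibitem{Row} K. Rowan, Arch. Ration. Mech. Anal. \textbf{248}, 93 (2024).
\bibitem{GGM} L. Galeati, F. Grotto, and M. Maurelli, Probab. Theory Relat. Fields \textbf{196}, 255 (2026).
\bibitem{DGP} T. D. Drivas, L. Galeati, and U. Pappalettera, \emph{Anomalous dissipation and regularization in isotropic Gaussian turbulence}, arXiv:2509.10211.
\bibitem{BP} M. Bagnara and U. Pappalettera, \emph{A sharp $W^{s,p}$ threshold for Kraichnan's passive scalar}, arXiv:2612.46979.
\bibitem{AZ} S. Armstrong and S. Zahedi, \emph{Anomalous scaling of structure functions in self-similar random incompressible flows}, arXiv:2612.50939.
\bibitem{Dri} T. D. Drivas, \emph{Mathematical theorems on turbulence}, arXiv:2601.09619.
\bibitem{Davie} A. M. Davie, Int. Math. Res. Not. \textbf{2007}, rnm124 (2007).
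\bibitem{GHSS} A. Georgakopoulos, J. Haslegrave, T. Sauerwald, and J. Sylvester, Combin. Probab. Comput. \textbf{31}, 73 (2022).
\bibitem{HM} M. Hairer and J. C. Mattingly, \emph{Yet another look at Harris' ergodic theorem for Markov chains}, Progr. Probab. \textbf{63}, 109 (2011).
\bibitem{CKN} L. Caffarelli, R. Kohn, and L. Nirenberg, Compositio Math. \textbf{53}, 259 (1984).
\bibitem{Davies} E. B. Davies, \emph{Heat Kernels and Spectral Theory} (Cambridge University Press, Cambridge, 1989).
\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes} (Springer, Berlin, 1979).
\end{thebibliography}

\end{document}
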